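\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\sF}{\mathsf F}
\newcommand{\sW}{\mathsf W}
\newcommand{\ii}{\mathbf i}
\newcommand{\jj}{\mathbf j}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Polynomial mixing at the discontinuous transition]{Multiscale Poincar\'e inequalities for planar Potts models:\\ Polynomial mixing at the discontinuous transition}
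\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $q>4$ the planar random-cluster model has two coexisting phases at its critical point, and its heat-bath dynamics on a torus is exponentially slow. Free or wired boundary conditions select one phase and should remove this slowdown. On an $n\times n$ box, however, the best known bound on the mixing time was $\exp(n^{o(1)})$, and it required $q$ to be large. We prove a polynomial bound for every $q>4$, on every finite subgraph of $\Z^2$. The same follows for the Swendsen--Wang dynamics of the critical Potts model with $q\ge5$ colors. The proof rests on a multiscale Poincar\'e inequality for the pure phases, in the spirit of Duerinckx and Gloria, which we use to translate an order-disorder interface at polynomial cost.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

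Multiscale functional inequalities, introduced by Duerinckx and Gloria~\cite{DG1,DG2}, bound the fluctuations of a function of a random field by its sensitivity to changes of the field on balls of all sizes, large balls being discounted by a weight. They were designed for fields whose dependence is usually, but not always, of short range, and they are used in~\cite{DG1} to prove concentration estimates. A pure phase at a first-order transition is a field of this kind, since it contains rare large droplets of the competing phase. In this article we apply the idea to a different problem, the mixing time of Markov chains at such a transition.

Consider the random-cluster model on an $n\times n$ box with free or wired boundary conditions. Away from the critical point its heat-bath dynamics mixes rapidly~\cite{BS}, and so does the Swendsen--Wang dynamics of the associated Potts model~\cite{Ull}. For $q>4$ the transition is discontinuous~\cite{DGHMT}, and at the critical point both dynamics are exponentially slow on the torus~\cite{BCT,GL1}. With free boundary conditions the ordered phase should instead recede from the boundary and disappear in polynomial time. Gheissari and Lubetzky~\cite{GL1} proved the bound $\exp(n^{o(1)})$ for sufficiently large $q$; see also~\cite{GL2}. To our knowledge this has remained the best estimate from an arbitrary initial state. (Well-chosen initial states, for which no macroscopic interface has to move, are treated in~\cite{GS}.) We establish a polynomial bound in the whole range $q>4$.

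The parallel question for the low-temperature Ising model with plus boundary conditions was studied in~\cite{Mar,MT,LMST}, and a polynomial bound was recently obtained by Ganguly and Gheissari~\cite{GG}. Their key step is the fast mixing of the interface under Dobrushin boundary conditions. We do not prove that the interface mixes. We only show that its equilibrium law can be translated, and this requires no information on surface tension or on Gaussian fluctuations.

\medskip
\noindent{\bf Notation.}
\begin{itemize}
\item The real number $q>4$ is fixed. Constants $C\ge1$ depend only on $q$ and may change from line to line, and $\lesssim$ and $O(\cdot)$ refer to such constants.
\item Distances are taken in the supremum norm $|\cdot|$. We set $B_r(x):=x+[-r,r]^2$, $\ii:=(1,0)$ and $\jj:=(0,1)$.
\item Edges of $\Z^2$ are closed unit segments, and \emph{squares} are closed faces of $\Z^2$. A rectangle with integer corners is identified with the set of edges that it contains.
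\item For a finite set $G$ of edges, $|G|$ is its cardinality, $V(G)$ is the set of its endpoints, $k(G)$ is the number of components of the graph $(V(G),G)$, and $G^*=\{e^*:e\in G\}$ is the set of dual edges.
\item A configuration $\omega$ is identified with its set of open edges. We write $\nabla_ef(\omega):=f(\omega\cup\{e\})-f(\omega\setminus\{e\})$ and $|\nabla f|^2:=\sum_e(\nabla_ef)^2$.
\item The expectation of $f$ under $\nu$ is $\nu[f]$.
\end{itemize}

\subsection{Random-cluster measures and their dynamics}
The weight of a finite configuration is
\[w(\omega):=q^{\frac12|\omega|-|V(\omega)|+k(\omega)}.\]
Opening an edge multiplies it by $q^{1/2}$ if the endpoints were already connected, and by $q^{-1/2}$ otherwise. In particular, modifying $j$ edges changes the weight by a factor at most $q^{j/2}$. We refer to this as \emph{finite energy}.

\begin{defin}
For disjoint finite sets of edges $O,U$, let $\phi_U^O$ be the probability measure proportional to $w$ on $\{\omega:O\subset\omega\subset O\cup U\}$. Its \emph{heat-bath dynamics}, with semigroup $P_t^{O,U}$, updates each edge of $U$ at rate one. The edge becomes open with probability $\frac{\sqrt q}{1+\sqrt q}$ if its endpoints are connected by the other open edges, and with probability $\frac1{1+\sqrt q}$ otherwise.
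\end{defin}

The measure $\phi_G:=\phi_G^\varnothing$ is the random-cluster measure on $G$ with \emph{free} boundary conditions at $p_c=\frac{\sqrt q}{1+\sqrt q}$. Its partition function is $Z(G):=\sum_{\omega\subset G}w(\omega)$. The \emph{wired} dynamics on $G$ is defined by the same update rule, with all edges of $\Z^2$ outside $G$ kept open. The mixing time $\tmix$ is the first time at which the law of the dynamics is within total variation distance $\frac14$ of equilibrium for every initial state.

We use two standard properties, for which we refer to~\cite{Gri}.
\begin{itemize}
\item \emph{Monotonicity.} Run all dynamics with the same clocks and the same uniform variables. If $O\subset O'$ and $O\cup U\subset O'\cup U'$, an inclusion between the initial states for $(O,U)$ and $(O',U')$ persists at all times. In particular $\phi_G$ is stochastically increasing in $G$.
\item \emph{Domain Markov property.} Under $\phi_G$, given the open clusters of a set of vertices, the rest of the configuration has law $\phi_{G'}$, where $G'$ consists of the edges of $G$ that do not touch these clusters.
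\end{itemize}
The only deep input is the theorem of Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion~\cite{DGHMT}: for $q>4$, the radius of the cluster of the origin has an exponential tail under the free infinite-volume measure at $p_c$. By monotonicity, for all finite $G$, all $x\in\Z^2$ and all integers $r\ge0$,
\begin{equation}\label{eq:decay}
\phi_G\big(x\text{ is connected to }\partial B_r(x)\big)\le Ce^{-r/C}.
\end{equation}

\subsection{Polynomial mixing}\label{sub:mix}
Our main result needs no assumption on the shape of the domain.

\begin{theor}\label{th:main}
For every $q>4$ there is a constant $C$ such that, for every nonempty finite set $G$ of edges of $\Z^2$, the critical heat-bath dynamics on $G$ with free or wired boundary conditions satisfies
\[\tmix\le C|G|^C.\]
\end{theor}

For integer $q$, one step of the critical Swendsen--Wang dynamics opens each monochromatic edge of a $q$-coloring of the vertices with probability $p_c$, and then recolors the open clusters independently and uniformly. Under monochromatic boundary conditions, the clusters that touch the boundary keep its color.

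\begin{cor}\label{cor:main}\
\begin{enumerate}[(i)]
\item Let $q\ge5$ be an integer. The critical Swendsen--Wang dynamics mixes in at most $C|G|^C$ steps on every finite $G$ with free boundary conditions, and on every box $G$ with monochromatic boundary conditions.
\item Let $q>4$. For every finite $G$, the law at time $t$ of the free heat-bath dynamics started from $\varnothing$ is within total variation distance $C|G|\exp(-t^{1/C})$ of $\phi_G$.
\end{enumerate}
\end{cor}

\begin{rem}
Ullrich~\cite{Ull} proved that the Swendsen--Wang dynamics on the $n\times n$ grid mixes in polynomial time at each non-critical temperature. For $q\ge5$, item~(i) supplies the one missing temperature. Our exponents depend on $q$ through~\eqref{eq:decay}, and we make no claim about their optimal values.
\end{rem}

\subsection{A multiscale Poincar\'e inequality}\label{sub:msg}
For a set $B$ of edges, let $\Var_B[f]$ be the conditional variance of $f$ given $\omega\setminus B$. Let $\osc_Bf$ be the supremum of $|f(\omega)-f(\omega')|$ over pairs that agree outside $B$. The following is a version of the multiscale Poincar\'e inequality of~\cite{DG1}, with exponential weight and with the oscillation taken in supremum norm. On each scale one may use either the weight or the conditional variance.

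\begin{prop}\label{prop:msg}
Let $G$ be a finite set of edges.
\begin{enumerate}[(i)]
\item For every function $f$,
\[\Var_{\phi_G}[f]\lesssim\sum_{x\in V(G)}\sum_{r=1}^\infty r^2\min\Big\{\phi_G\big[\Var_{B_r(x)}[f]\big],\ e^{-r/C}\big(\osc_{B_r(x)}f\big)^2\Big\}.\]
\item For every function $f$ with values in $[0,1]$ and every integer $r\ge1$,
\[\Var_{\phi_G}[f]\le e^{Cr}\phi_G\big[|\nabla f|^2\big]+C|G|e^{-r/C}.\]
\end{enumerate}
\end{prop}

With $r$ a large multiple of $\log|G|$, item~(ii) is a weak Poincar\'e inequality in the sense of~\cite{RW}, with a polynomial constant and a polynomially small remainder. By itself it says nothing about initial states in the ordered phase, which have exponentially small probability.

\subsection{Displacement of an interface}\label{sub:shift}
For a large integer $n$ set $R:=[-8n^2,8n^2]\times[-n,n]$, and let $\partial R$ be the set of edges on its boundary. For integers $|h|\le2n^2$ define
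\[M_h:=\big\{e\in\partial R:e\subset\{x_1\le h\}\big\},\qquad\mu_h:=\phi^{M_h}_{R\setminus M_h}.\]
Under $\mu_h$ an interface joins $(h,n)$ to $(h,-n)$. The ordered phase lies to the west of it and the disordered phase to the east.

\begin{prop}\label{prop:shift}
Let $n\ge C$, and let $f$ be a function of $\omega\subset R$ with values in $[0,1]$.
\begin{enumerate}[(i)]
\item For $-2n^2<h\le2n^2$,
\[\big|\mu_h[f]-\mu_{h-1}[f]\big|\le n^C\mu_{h-1}\big[|\nabla f|^2\big]^{\frac12}+Cn^{-6}.\]
\item If $f$ depends only on the edges of $B_{n-1}(0)$, then
\[\big|\mu_{2n^2}[f]-\phi^{\partial R}_{R\setminus\partial R}[f]\big|+\big|\mu_{-2n^2}[f]-\phi_R[f]\big|\lesssim n^{-6}.\]
\end{enumerate}
\end{prop}

To prove Theorem~\ref{th:main} we place $G$ in the middle of $R$ and drag the interface across it. To prove item~(i) we translate the interface gradually, starting from one end. The moved and unmoved parts meet along a seam of length $O(\log n)$, and Proposition~\ref{prop:msg} lets the two phases adjust each time the seam advances.

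Several devices are borrowed. Pushing an interface through a box by monotonicity goes back to Martinelli~\cite{Mar}. Pairing an interpolating configuration with its complement is the encoding argument of Jerrum and Sinclair~\cite{JS}. Weak Poincar\'e inequalities along a slowly varying sequence of measures are used for simulated annealing in~\cite{HMRW}. The martingale proof of Proposition~\ref{prop:msg}(i) is modelled on the action radius argument of~\cite{DG2}, and Lemma~\ref{lem:local} is a simple instance of the passage from exponential decay to spatial mixing studied in~\cite{Ale}.

\section{Multiscale Poincar\'e inequality}

Here we establish the inequality of Section~\ref{sub:msg}. We first record that free measures depend locally on the graph.

\begin{lem}\label{lem:local}
If two finite sets $G,G'$ have the same edges in $B_{2r}(x)$, then the laws of $\omega\cap B_r(x)$ under $\phi_G$ and $\phi_{G'}$ are within total variation distance $Ce^{-r/C}$.
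\end{lem}

\begin{proof}
By the triangle inequality we may take $G'=G\cap B_{2r}(x)$. Under $\phi_G$, reveal the clusters of all vertices at distance at least $2r$ from $x$. The rest has law $\phi_{G''}$ for some $G''\subset G'$. An edge $e\in G\cap B_r(x)$ belongs to $G''$ except with probability $Ce^{-r/C}$, by~\eqref{eq:decay}. Hence
\[0\le\phi_G(e\in\omega)-\phi_{G'}(e\in\omega)\le Ce^{-r/C}.\]
A monotone coupling and a union bound over $e$ finish the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:msg}(i): Decomposition over scales}
Enumerate $V(G)$ as $x_1,\dots,x_N$. Let $\mathcal F_i$ be generated by the open clusters of $x_1,\dots,x_i$, viewed as graphs, and set $d_ig:=\phi_G[g\,|\,\mathcal F_i]-\phi_G[g\,|\,\mathcal F_{i-1}]$. Each $d_i$ is an orthogonal projection in $L^2(\phi_G)$, and $\Var_{\phi_G}[f]=\sum_i\|d_if\|_2^2$. The argument has two steps.

\step1 If $g$ does not depend on the edges of $B_r(x_i)$, then
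\begin{equation}\label{eq:incr}
\|d_ig\|_2^2\lesssim e^{-r/C}\|g\|_\infty^2.
\end{equation}

We may assume $r\ge8$ and $\|g\|_\infty\le1$. Set $x:=x_i$ and $j:=\lfloor r/4\rfloor$, and condition on $\mathcal F_{i-1}$. If $x$ lies in a revealed cluster, then $d_ig=0$. Otherwise the unrevealed configuration has law $\phi_{G'}$ for some $G'$. The increment $\zeta:=d_ig$ is then a function of the cluster of $x$, with
\[|\zeta|\le2,\qquad\phi_{G'}[\zeta]=0,\qquad\phi_{G'}[\zeta^2]=\phi_{G'}[\zeta g].\]
Now reveal the clusters of all vertices at distance at least $r$ from $x$. This determines $g$. Except with probability $Ce^{-r/C}$ these clusters avoid $B_{2j}(x)$, and then the rest has law $\phi_{G''}$ with $G''=G'$ in $B_{2j}(x)$. By~\eqref{eq:decay} and Lemma~\ref{lem:local}, the laws of the cluster of $x$ under $\phi_{G''}$ and $\phi_{G'}$ are within distance $Ce^{-r/C}$. So $|\phi_{G''}[\zeta]|\lesssim e^{-r/C}$, which gives $\phi_{G'}[\zeta g]\lesssim e^{-r/C}$ and~\eqref{eq:incr}.

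\step2 Summation over scales.

Fix $i$ and let $f_r$ be the conditional expectation of $f$ given $\omega\setminus B_r(x_i)$. Then $f_0=f$, and $f_r$ is constant for large $r$. Thus $d_if=\sum_{r\ge1}d_ig_r$ with $g_r:=f_{r-1}-f_r$. The function $g_r$ does not depend on the edges of $B_{r-1}(x_i)$, and it is a conditional expectation of $f-f_r$. Therefore
\[\|g_r\|_2^2\le\phi_G\big[\Var_{B_r(x_i)}[f]\big],\qquad\|g_r\|_\infty\le\osc_{B_r(x_i)}f.\]
By the Cauchy--Schwarz inequality, $\|d_if\|_2^2\lesssim\sum_rr^2\|d_ig_r\|_2^2$. We bound $\|d_ig_r\|_2^2$ both by $\|g_r\|_2^2$ and by~\eqref{eq:incr}, and sum over $i$.\qed

\subsection{Proof of Proposition~\ref{prop:msg}(ii): Small scales}
We use the usual canonical paths in a box. Let $\rho$ be the conditional law of $\omega\cap B_r(x)$ given the other edges. List the edges $e_1,\dots,e_N$ of $G\cap B_r(x)$ in the lexicographic order of their midpoints. For each $j$, at most $Cr$ vertices are incident to more than one of the sets $\{e_1,\dots,e_j\}$, $\{e_{j+1},\dots,e_N\}$ and $G\setminus B_r(x)$. Hence $w$ factorizes over these three sets up to a factor $e^{Cr}$. It follows that the product of the marginals of $\rho$ on the first two sets is at most $e^{Cr}\rho$.

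Let $\omega,\omega'$ be independent samples of $\rho$. Let $\eta_j$ agree with $\omega'$ on $e_1,\dots,e_j$ and with $\omega$ elsewhere. Its law is the product just considered, so
\[\Var_\rho[f]=\tfrac12\mathbb E\big[(f(\eta_N)-f(\eta_0))^2\big]\le N\sum_{j=1}^N\mathbb E\big[(\nabla_{e_j}f)^2(\eta_j)\big]\le e^{Cr}\sum_{j=1}^N\rho\big[(\nabla_{e_j}f)^2\big].\]
In item~(i) we use this estimate on the scales up to $r$, and $\osc f\le1$ on the larger scales. An edge lies in at most $Cr^2$ boxes of each radius up to $r$, and item~(ii) follows.\qed

\section{Displacement of an interface}

We now turn to the estimates of Section~\ref{sub:shift}. After describing the measures that are used to interpolate, we prove one geometric property of the interface, and then Proposition~\ref{prop:shift}.

\subsection{Patterns}
A pattern freezes some edges so that the remaining ones split into a free part and a wired part.

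\begin{defin}
A \emph{pattern} is a labelling $s$ of the edges of $\Z^2$ by $\{0,\sF,\sW,1\}$, with finitely many labels different from $0$, such that:
\begin{enumerate}
\item[(P1)] no edge labelled $\sF$ shares an endpoint with an edge labelled $\sW$ or $1$;
\item[(P2)] no edge labelled $\sW$ lies on a common square with an edge labelled $\sF$ or $0$.
\end{enumerate}
Let $\Omega(s)$ be the set of configurations in which the edges labelled $0$ are closed and those labelled $1$ are open. Set $Z(s):=\sum_{\omega\in\Omega(s)}w(\omega)$, and let $\nu_s$ be the probability measure proportional to $w$ on $\Omega(s)$. We call $s$ a \emph{pattern in $R$} if it vanishes outside $R$.
\end{defin}

\begin{lem}\label{lem:pattern}
For a pattern $s$ put $F:=s^{-1}(\sF)$, $W:=s^{-1}(\sW)$ and $H:=s^{-1}(\{\sW,1\})$.
\begin{enumerate}[(i)]
\item Under $\nu_s$, the configurations $\omega\cap F$ and $(W\setminus\omega)^*$ are independent, with laws $\phi_F$ and $\phi_{W^*}$.
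\item We have $Z(s)=q^{k(H)}e^{\Phi(s)}$ with $\Phi(s)=\sum_{x\in\Z^2}\Psi_x(s)$. The functions $\Psi_x$ are bounded by $C$ and are translates of one another. Moreover $\Psi_x(s)=0$ if all edges at $x$ are labelled $0$, and
\begin{equation}\label{eq:quasi}
|\Psi_x(s)-\Psi_x(\tilde s)|\lesssim e^{-r/C}\qquad\text{whenever $s=\tilde s$ on $B_r(x)$.}
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
We claim that for $\omega\in\Omega(s)$,
\begin{equation}\label{eq:factor}
w(\omega)=w(H)\,w(\omega\cap F)\,w\big((W\setminus\omega)^*\big).
\end{equation}
By (P1), $w(\omega)=w(\omega\cap F)w(\omega\cap H)$. It remains to check that $w(H\setminus A)=w(H)w(A^*)$ for $A\subset W$, which we do by induction on $A$. Let $e\in W\setminus A$. By planar duality, the endpoints of $e$ are connected in $H\setminus(A\cup\{e\})$ if and only if those of $e^*$ are not connected in $A^*\cup(H^c)^*$. By (P2) no edge of $(H^c)^*$ touches $W^*$, so this means that they are not connected in $A^*$. Hence removing $e$ from $H\setminus A$ and adding $e^*$ to $A^*$ multiply the respective weights by the same factor. This proves~\eqref{eq:factor} and item~(i).

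Summing~\eqref{eq:factor} gives the formula for $Z(s)$ with
\[\Phi(s):=\big(\tfrac12|H|-|V(H)|\big)\log q+\log Z(F)+\log Z(W^*).\]
Order the edges lexicographically by their midpoints, and set $F_{\le e}:=\{e'\in F:e'\le e\}$. By telescoping,
\[\log Z(F)=-\sum_{e\in F}\log\phi_{F_{\le e}}(e\notin\omega),\]
and likewise for $W^*$. Thus $\Phi(s)$ is a sum of terms indexed by vertices, edges and dual edges. Let $\Psi_x(s)$ collect the terms indexed by $x$, by the edges $[x,x+\ii]$ and $[x,x+\jj]$, and by their duals. All probabilities above are at least $(1+\sqrt q)^{-1}$, so $\Psi_x$ is bounded, and Lemma~\ref{lem:local} gives~\eqref{eq:quasi}.
\end{proof}

The multiscale Poincar\'e inequality allows us to compare two patterns that differ on few edges. For $X\subset R$ define
\[D_Xf(\omega):=\sum_{\xi\subset X}|\nabla f|^2\big((\omega\setminus X)\cup\xi\big).\]

\begin{lem}\label{lem:link}
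Let $s$ be a pattern in $R$, let $f$ take values in $[0,1]$, and let $r\ge1$. Then
\begin{equation}\label{eq:wp}
\Var_{\nu_s}[f]\le e^{Cr}\nu_s\big[|\nabla f|^2\big]+C|R|e^{-r/C}.
\end{equation}
If $\tilde s$ is a pattern that agrees with $s$ outside a set $X\subset R$, then
\begin{equation}\label{eq:link}
\big|\nu_s[f]-\nu_{\tilde s}[f]\big|^2\le e^{C|X|}\Big(e^{Cr}\nu_s[D_Xf]+|R|e^{-r/C}\Big).
\end{equation}
\end{lem}

\begin{proof}
The first bound follows from Lemma~\ref{lem:pattern}(i), tensorization of the variance, and Proposition~\ref{prop:msg}(ii) on $F$ and on $W^*$.

For the second, assume $X\neq\varnothing$ and let $\eta$ have the law of $\omega\setminus X$ under $\nu_s$. Set $\xi:=X\cap s^{-1}(1)$ and $\tilde\xi:=X\cap\tilde s^{-1}(1)$. By finite energy, the laws of $\eta\cup\xi$ and $\eta\cup\tilde\xi$ are at most $e^{C|X|}\nu_s$ and $e^{C|X|}\nu_{\tilde s}$, respectively. Changing one edge at a time gives $|f(\eta\cup\xi)-f(\eta\cup\tilde\xi)|^2\le|X|D_Xf(\eta)$. Hence
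\[\big|\nu_s[f]-\nu_{\tilde s}[f]\big|^2\le e^{C|X|}\big(\Var_{\nu_s}[f]+\Var_{\nu_{\tilde s}}[f]+\nu_s[D_Xf]\big).\]
Apply~\eqref{eq:wp} to both variances and use $|\nabla f|^2\le D_Xf$. Since $D_Xf$ depends only on $\omega\setminus X$, finite energy gives $\nu_{\tilde s}[D_Xf]\le e^{C|X|}\nu_s[D_Xf]$, and~\eqref{eq:link} follows.
\end{proof}

\subsection{Hulls and interfaces}\label{sub:hull}
For $M_h\subset\omega\subset R$, the \emph{hull} $K(\omega)$ is the union of the open cluster of $M_h$, drawn in the plane, and of the bounded components of its complement. The hulls at level $h$ are exactly the connected unions $K$ of edges and squares that satisfy $M_h\subset K\subset R$ and have connected complement. To a hull we associate a labelling $s_K$ as follows.
\begin{itemize}
\item An edge contained in $K$ is labelled $\sW$ if both adjacent squares are in $K$, and $1$ otherwise.
\item Any other edge is labelled $\sF$ if it lies in $R$ and is disjoint from $K$, and $0$ otherwise.
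\end{itemize}
This is a pattern in $R$, and its set $H$ is connected. The same rule defines patterns $s_R$ and $s_\varnothing$, whose measures are $\phi^{\partial R}_{R\setminus\partial R}$ and $\phi_R$.

The edges labelled $1$ form the boundary $\partial K$, which is connected and contains $M_h$. A configuration has hull $K$ exactly when $\partial K$ is open and all edges that touch $K$ without lying in it are closed. In other words,
\begin{equation}\label{eq:cond}
\{K(\omega)=K\}=\Omega(s_K),\qquad\mu_h\big(\cdot\,\big|\,K(\omega)=K\big)=\nu_{s_K}.
\end{equation}

Walk once around $\partial K$, keeping the complement of $K$ on the left. This closed walk uses each directed edge at most once, and it obeys a local rule. On reaching a vertex it inspects the edges to the left, ahead, to the right and behind, in this order. It finds the label $0$ until it meets an edge labelled $1$, and it leaves by that edge. One part of the walk runs along $M_h$ from $b:=(h,-n)$ to $a:=(h,n)$, with the outside of $R$ on its left. The remaining part
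\[\gamma=(\gamma_0,\dots,\gamma_m),\qquad\gamma_0=a,\quad\gamma_m=b,\quad m\le2|R|,\]
is the \emph{interface}. It determines $K$. It also contains the boundary of $K$ relative to $R$, and therefore
\begin{equation}\label{eq:pure}
K\cap D\in\{\varnothing,R\cap D\}\qquad\text{for every rectangle $D$ that does not meet $\gamma$.}
\end{equation}

The next lemma says that the interface does not make a large detour between nearby points.

\begin{lem}\label{lem:arc}
For all vertices $x,y$ of $R$ and all integers $r\ge1$,
\[\mu_h\Big(\exists\,i\le j:\ \gamma_i=x,\ \gamma_j=y,\ \{\gamma_i,\dots,\gamma_j\}\not\subset B_r(x)\Big)\le Ce^{C|x-y|-r/C}.\]
\end{lem}

\begin{proof}
We may assume $r\ge|x-y|+3$. Fix a shortest lattice path $P$ from $x$ to $y$. It lies in $R\cap B_{|x-y|}(x)$. Define $\omega^+$ by opening the edges of $P$. Define $\omega^-$ by closing all edges that touch $P$ and are not in $M_h$. Their hulls satisfy $K^-\subset K\subset K^+$.

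On the event of the lemma, some step $e$ of $\gamma$ between times $i$ and $j$ is at distance at least $r-|x-y|$ from $P$. Let $S$ be the square on the left of this step. It is not contained in $K$. Note also that $P\subset K^+$.

\step1 Either $e$ is not connected to $M_h$ in $\omega^-$, or $S\subset K^+$.

Suppose that both fail. Let $\Gamma$ be the boundary of the $\frac14$-neighborhood of $K$. It is a Jordan curve that runs parallel to the boundary walk. Form a first closed curve from $P$, the portion of $\Gamma$ parallel to $(\gamma_i,\dots,\gamma_j)$, and two short segments in $B_{1/4}(x)$ and $B_{1/4}(y)$.

A second closed curve starts at the center of $S$ and goes to the midpoint of $e$. It follows an open path of $\omega^-$ until it first reaches a vertex $z$ of $M_h$. This path, including $z$, is disjoint from $P$. From $z$ the curve goes to the midpoint of an edge of $M_h$ at $z$, and on to the center of the adjacent square outside $R$. Here it crosses $\Gamma$, but not in the portion parallel to $\gamma$. It returns to the center of $S$ by a dual lattice path in the connected complement of $K^+$. This last piece stays at distance at least $\frac12$ from $K^+$, so it avoids $\Gamma$ and $P$.

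The two closed curves meet exactly once, between the center of $S$ and the midpoint of $e$, and they cross there. This is impossible in the plane.

\step2 Conclusion.

Let $E$ be the set of configurations that contain an open path of edges labelled $\sF$, or a dual path crossing only closed edges labelled $\sW$, which comes within distance $1$ of $P$ and has diameter at least $r-|x-y|-2$. Labels refer to the hull of the configuration itself. By~\eqref{eq:cond}, Lemma~\ref{lem:pattern}(i) and~\eqref{eq:decay},
\[\mu_h(E)\lesssim(|x-y|+1)\,e^{-(r-|x-y|)/C}.\]

Suppose first that $e$ is not connected to $M_h$ in $\omega^-$. Since it is in $\omega$, its cluster in $\omega^-$ comes within distance $1$ of $P$. This cluster borders $S$, so it lies in the unbounded component of the complement of the cluster of $M_h$. It is thus disjoint from $K^-$, and $\omega^-\in E$.

Suppose next that $S\subset K^+$. The curve $\Gamma$ crosses only closed edges of $\omega$, so following it gives a dual path through such edges from $S$ to the outside of $R$. This path must cross $\partial K^+$, hence an edge of $P$. Until it first crosses $P$, it stays in $K^+$ and crosses only closed edges of $\omega^+$. So $\omega^+\in E$.

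The maps $\omega\mapsto\omega^\pm$ modify a deterministic set of at most $C(|x-y|+1)$ edges of $R\setminus M_h$. By finite energy, $\mu_h(\omega^\pm\in E)\le e^{C(|x-y|+1)}\mu_h(E)$, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:shift}: Translation along a seam}
Let $\ell:=\lceil A_1\log n\rceil$ and $L:=A_2\ell$, where $A_1$ and then $A_2$ are large integers depending only on $q$. We choose $A_1$ so that $|R|e^{-\ell/C}\le1$ for the constant in~\eqref{eq:quasi}. Call a hull \emph{good} if $\gamma\subset B_{n^2}(a)$ and if
\begin{equation}\label{eq:good}
\{\gamma_i,\dots,\gamma_j\}\subset B_L(\gamma_i)\qquad\text{whenever $i\le j$ and $|\gamma_i-\gamma_j|\le3\ell$.}
\end{equation}
By Lemma~\ref{lem:arc} and a union bound, we can choose $A_2$ so that for $n\ge C$ the hull is good with $\mu_h$-probability at least $1-n^{-6}$, at every level $h$. Any factor $e^{CL}$ is bounded by a power of $n$ that depends only on $q$.

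A good hull at level $h$ lies in $\{x_1\le h+n^2\}$, and by~\eqref{eq:pure} it contains $R\cap\{x_1<h-n^2\}$. Its pattern therefore agrees on $B_{n^2-3}(0)$ with $s_R$ if $h=2n^2$, and with $s_\varnothing$ if $h=-2n^2$. Item~(ii) now follows from~\eqref{eq:cond} and Lemmas~\ref{lem:pattern}(i) and~\ref{lem:local}.

Item~(i) takes five steps. We write $\mu:=\mu_{h-1}$, and $Z_h$ denotes the normalizing constant of $\mu_h$.

\step1 Translation of the whole interface.

For a good hull $K$ at level $h$, let $K':=(K-\ii)\cap R$. This amounts to deleting a full column of squares at the left end. So $K\mapsto K'$ is a bijection onto the good hulls at level $h-1$, and $K'$ has interface $\gamma-\ii$. Write $s:=s_K$ and $s':=s_{K'}$. These patterns have the following properties, the last one by~\eqref{eq:pure}.
\begin{itemize}
\item Both equal $1$ on $M_{h-1}$. Both agree with $s_R$ on $\{x_1\le-4n^2\}$ and with $s_\varnothing$ on $\{x_1\ge4n^2\}$.
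\item We have $s'(e-\ii)=s(e)$ for all edges $e$ in $\{|x_1|\le7n^2\}$.
\item If $s(e)\ne s'(e)$, then $e$ is within distance $2$ of a vertex of $\gamma$.
\end{itemize}
By~\eqref{eq:quasi}, up to an error $O(e^{-n^2/C})$, the term $\Psi_x(s')$ equals $\Psi_{x+\ii}(s)$ if $-5n^2\le x_1<5n^2$, and equals $\Psi_x(s)$ otherwise. The sum over $x\in V(R)$ telescopes, and another use of~\eqref{eq:quasi} gives
\[\log\frac{Z(s')}{Z(s)}=\Phi(s')-\Phi(s)=\sum_{x:\,x_1=5n^2}\Psi_x(s_\varnothing)-\sum_{x:\,x_1=-5n^2}\Psi_x(s_R)+O(n^{-6}).\]
The main term does not depend on $K$. Set $p_K:=Z(s)/Z_h$ and $p'_K:=Z(s')/Z_{h-1}$. Their ratio is constant up to a factor $1+O(n^{-6})$, and each family sums to $1+O(n^{-6})$ over good hulls. Hence
\begin{equation}\label{eq:pK}
p'_K=\big(1+O(n^{-6})\big)p_K.
\end{equation}
In view of~\eqref{eq:cond}, this yields
\begin{equation}\label{eq:reduce}
\big|\mu_h[f]-\mu[f]\big|\le\sum_{K\text{ good}}p_K\big|\nu_s[f]-\nu_{s'}[f]\big|+Cn^{-6}.
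\end{equation}

\step2 Interpolating patterns.

Fix a good $K$ and let $T_K:=m+2L+1$. Set $z_t:=\gamma_t$ for $0\le t\le m$, and $z_t:=b-(t-m)\jj$ for $m<t\le T_K$. Let $Q_t:=B_{2L}(z_t)$; its boundary is the seam. Call $\{\gamma_i:i\le t\}$ the \emph{head} and $\{\gamma_j:j>t\}$ the \emph{tail}. Let $N_t$ be the set of edges that are not contained in $Q_t$ and are within distance $2$ of the head. Define two labellings by
\[(\bar u_t,\bar v_t):=(s',s)\quad\text{on }N_t,\qquad(\bar u_t,\bar v_t):=(s,s')\quad\text{elsewhere}.\]
We have $\bar u_0=s$ because $N_0$ is empty, and $\bar u_{T_K}=s'$ because $Q_{T_K}$ is disjoint from $R$.

Outside $Q_t$ the head and the tail are far apart:
\begin{equation}\label{eq:sep}
\text{if $x\notin Q_t$, then $B_{\ell+2}(x)$ does not meet both the head and the tail.}
\end{equation}
Indeed, if it contained $\gamma_i$ and $\gamma_j$ with $i\le t<j$, then~\eqref{eq:good} would give $|\gamma_t-\gamma_i|\le L$, and so $|x-z_t|\le L+\ell+2\le2L$.

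Let $x$ be a vertex and let $0\le r\le\ell$ be an integer with $\dist(x,\partial Q_t)>r$. Then on $B_r(x)$,
\begin{equation}\label{eq:struct}
(\bar u_t,\bar v_t)=\begin{cases}(s,s'),&\text{if $x\in Q_t$ or $B_{r+2}(x)$ misses the head;}\\ (s',s),&\text{otherwise.}\end{cases}
\end{equation}
In the first case no edge of $B_r(x)$ is in $N_t$. In the second case $B_r(x)$ is disjoint from $Q_t$, and $B_{r+2}(x)$ misses the tail by~\eqref{eq:sep}. So every edge of $B_r(x)$ on which $s\ne s'$ belongs to $N_t$.

By~\eqref{eq:struct} with $r=1$, an edge labelled $\sF$ or $\sW$ can violate (P1) or (P2) in $\bar u_t$ or $\bar v_t$ only if both its endpoints are within distance $1$ of $\partial Q_t$. On all violating edges, replace $\sF$ by $0$ and $\sW$ by $1$. This preserves the classes $\{\sF,0\}$ and $\{\sW,1\}$, so it creates no new violation. We obtain patterns $u_t,v_t$ in $R$ with the following properties.
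\begin{enumerate}[(a)]
\item We have $u_0=s$ and $u_{T_K}=s'$.
\item Formula~\eqref{eq:struct} holds for $(u_t,v_t)$ if $0\le r\le\ell$ and $\dist(x,\partial Q_t)>r+1$.
\item Both patterns equal $1$ on $M_{h-1}$. Thus $\mu(\Omega(u_t))=Z(u_t)/Z_{h-1}$ and $\nu_{u_t}=\mu(\cdot\,|\,\Omega(u_t))$, and likewise for $v_t$.
\item The patterns $u_t$ and $u_{t+1}$ agree outside $X(z_t)$, where $X(z)$ is the set of edges of $R\setminus M_{h-1}$ within distance $5$ of $\partial B_{2L}(z)$. Note that $|X(z)|\lesssim L$.
\end{enumerate}
For (d), observe that $Q_{t+1}$ is a unit translate of $Q_t$, and that the edges within distance $2$ of the new vertex of the head, if there is one, lie in both boxes.

\step3 Weights of the interpolating patterns.

We show that for $0\le t\le T_K$,
\begin{equation}\label{eq:weights}
p_K\le e^{CL}\mu\big(\Omega(u_t)\big)^{\frac12}\mu\big(\Omega(v_t)\big)^{\frac12}.
\end{equation}
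By (b), away from the seam the pair $(u_t,v_t)$ is locally a permutation of $(s,s')$. With~\eqref{eq:quasi} and the boundedness of $\Psi_x$, this gives
\[\big|\Psi_x(u_t)+\Psi_x(v_t)-\Psi_x(s)-\Psi_x(s')\big|\lesssim e^{-\ell/C}+e^{-\dist(x,\partial Q_t)/C}.\]
By the choice of $\ell$, the sum over $x\in V(R)$ is at most $CL$. Since $k(H)=1$ for $s$ and $s'$, and $k(H)\ge0$ for any pattern, Lemma~\ref{lem:pattern}(ii) yields
\[Z(s)Z(s')=q^2e^{\Phi(s)+\Phi(s')}\le e^{CL}Z(u_t)Z(v_t).\]
The set $M_h\setminus M_{h-1}$ has two edges, so $Z_{h-1}\lesssim Z_h$. Together with~\eqref{eq:pK} this gives $p_K^2\lesssim Z(s)Z(s')/Z_{h-1}^2$, and~\eqref{eq:weights} follows from (c).

\step4 Recovering the hull.

Let $\mathcal K(t,z)$ be the set of good hulls at level $h$ with $t<T_K$ and $z_t=z$. We show that for every configuration $\omega$,
\begin{equation}\label{eq:mult}
\#\{K\in\mathcal K(t,z):\omega\in\Omega(u_t)\}+\#\{K\in\mathcal K(t,z):\omega\in\Omega(v_t)\}\le e^{CL}.
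\end{equation}
Fix the labels of $s$ on all edges within distance $5$ of $\partial B_{2L}(z)$; there are at most $e^{CL}$ choices. It suffices to show that these labels and $\omega\in\Omega(u_t)$ determine $\gamma$.

We run the local rule of Section~\ref{sub:hull}, entering $a$ from $a-\ii$ and stopping just before the step from $b$ to $b-\ii$. Suppose that $\gamma_0,\dots,\gamma_i$ are known, and let $e$ be an edge inspected at $\gamma_i$, so that $s(e)\in\{0,1\}$. If $\dist(\gamma_i,\partial Q_t)\le3$, then $s(e)$ has been fixed. Otherwise we apply (b) with $x=\gamma_i$ and $r=2$.
\begin{itemize}
\item If $\gamma_i\notin Q_t$ and $i\le t$, then $u_t=s'$ on $B_2(\gamma_i)$. So $s(e)=s'(e-\ii)$ is the state of $e-\ii$ in $\omega$.
\item In the other cases $u_t=s$ on $B_2(\gamma_i)$, by~\eqref{eq:sep} if $\gamma_i\notin Q_t$ and $i>t$. So $s(e)$ is the state of $e$ in $\omega$.
\end{itemize}
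Which case applies depends only on $i,\gamma_i,t,z$. Hence the next step is determined. For $v_t$ the two readings are exchanged. This proves~\eqref{eq:mult}.

\step5 Conclusion.

By (d) we may apply~\eqref{eq:link} to $u_t$ and $u_{t+1}$. Taking for $r$ a large enough multiple of $L$, we obtain
\[\big|\nu_{u_t}[f]-\nu_{u_{t+1}}[f]\big|\le n^C\nu_{u_t}\big[D_{X(z_t)}f\big]^{\frac12}+n^{-9}.\]
We sum over $t<T_K\lesssim n^3$ and insert the result in~\eqref{eq:reduce}. By (a), (c) and~\eqref{eq:weights},
\[\big|\mu_h[f]-\mu[f]\big|\le n^C\sum_{t,z}\ \sum_{K\in\mathcal K(t,z)}\mu\big[\mathbf 1_{\Omega(u_t)}D_{X(z)}f\big]^{\frac12}\mu\big(\Omega(v_t)\big)^{\frac12}+Cn^{-6}.\]
By the Cauchy--Schwarz inequality and~\eqref{eq:mult}, the inner sum is at most $e^{CL}\mu[D_{X(z)}f]^{1/2}$. No edge of $X(z)$ is frozen under $\mu$, so finite energy gives $\mu[D_{X(z)}f]\le e^{CL}\mu[|\nabla f|^2]$. At most $Cn^6$ pairs $(t,z)$ contribute, and item~(i) follows.\qed

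\section{Application to mixing times}

It remains to deduce the statements of Section~\ref{sub:mix}.

\subsection{Proof of Theorem~\ref{th:main}: Polynomial mixing}
By planar duality, the map $\omega\mapsto(G\setminus\omega)^*$ turns the wired dynamics on $G$ into the free dynamics on $G^*$. So we only treat the free dynamics, and write $P_t:=P_t^{\varnothing,G}$. Translating the components of $G$ while keeping them disjoint does not affect it. We may thus assume $G\subset B_{n-1}(0)$, where $n\lesssim|G|$ and $n$ exceeds a large constant.

Let $\mathcal I$ be the set of increasing functions of $\omega\cap G$ with values in $[0,1]$. It is preserved by $P_t$. We proceed in three steps.

\step1 One change of measure.

Let $\nu$ and $\nu'=\phi^O_U$ be probability measures on configurations in $R$. Assume that for all functions $g$ of $\omega\cap U$ with values in $[0,1]$,
\begin{equation}\label{eq:hyp}
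\big|\nu[g]-\nu'[g]\big|\le n^{C_0}\nu'\big[|\nabla g|^2\big]^{\frac12}+C_0n^{-6}.
\end{equation}
For a suitable $C_0=C_0(q)$, this holds in the following two situations.
\begin{itemize}
\item We have $(\nu,\nu')=(\mu_h,\mu_{h-1})$. This is Proposition~\ref{prop:shift}(i).
\item The measures come from two patterns in $R$ that differ on at most one edge. By finite energy, the law of $\omega\cap U$ under $\nu$ is at most $C$ times its law under $\nu'$. So the left-hand side is at most $C\Var_{\nu'}[g]^{1/2}$, and we apply~\eqref{eq:wp} with $r$ a large multiple of $\log n$.
\end{itemize}

Set $T:=n^{2C_0+12}$. Given $f\in\mathcal I$, let $g(\omega):=(P_T^{O,U}f)\big(O\cup(\omega\cap U)\big)$. The Dirichlet form of $g$ equals $\sqrt q(1+\sqrt q)^{-2}\nu'[|\nabla g|^2]$. By the spectral theorem it is at most $\sup_{\lambda\ge0}\lambda e^{-2\lambda T}\le1/T$. Since $\nu'[g]=\nu'[f]$, assumption~\eqref{eq:hyp} gives $|\nu[g]-\nu'[f]|\lesssim n^{-6}$.

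By monotonicity, $P_Tf\le g$ if $G\subset O\cup U$, and $P_Tf\ge g$ if $O=\varnothing$ and $U\subset G$. Therefore, for all $f\in\mathcal I$,
\begin{align}
\nu[P_Tf]&\le\nu'[f]+Cn^{-6}&&\text{if }G\subset O\cup U,\label{eq:up}\\
\nu[P_Tf]&\ge\nu'[f]-Cn^{-6}&&\text{if $O=\varnothing$ and $U\subset G$.}\label{eq:down}
\end{align}

\step2 The full initial state.

We join the point mass at the configuration $R$ to $\phi_G$ in three stages.
\begin{enumerate}[(1)]
\item Start from the pattern equal to $1$ on $R$, and change the labels on $R\setminus\partial R$ to $\sW$ one at a time. This ends at $\phi^{\partial R}_{R\setminus\partial R}$.
\item Pass through $\mu_{2n^2},\mu_{2n^2-1},\dots,\mu_{-2n^2}$.
\item Start from $s_\varnothing$, whose measure is $\phi_R$, and change the labels on $R\setminus G$ from $\sF$ to $0$ one at a time. This ends at $\phi_G$.
\end{enumerate}
All labellings in (1) and (3) are patterns, and no edge of $G$ is ever frozen closed. So~\eqref{eq:up} applies to every change within a stage. Passing from one stage to the next alters the expectation of a function in $\mathcal I$ by at most $Cn^{-6}$, by Proposition~\ref{prop:shift}(ii). The total number $J$ of changes within stages satisfies $|G|\le J\lesssim n^3$. Since $P_T$ preserves $\mathcal I$, iteration gives
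\begin{equation}\label{eq:top}
P_{JT}f(G)\le\phi_G[f]+Cn^{-3}\qquad\text{for all }f\in\mathcal I.
\end{equation}

\step3 The empty initial state, and conclusion.

Start from the pattern identically equal to $0$, and change the labels on $G$ to $\sF$ one at a time. Then repeat the last pattern until there have been $J$ steps. Iterating~\eqref{eq:down} gives
\begin{equation}\label{eq:bottom}
P_{JT}f(\varnothing)\ge\phi_G[f]-Cn^{-3}\qquad\text{for all }f\in\mathcal I.
\end{equation}
In the monotone coupling, every trajectory lies between those started from $\varnothing$ and from $G$. Apply~\eqref{eq:top} and~\eqref{eq:bottom} to $f(\omega)=\mathbf 1_{e\in\omega}$ and sum over $e\in G$. The two extreme trajectories then differ at time $JT$ with probability at most $C|G|n^{-3}\lesssim n^{-1}$. This is less than $\frac14$ for $n$ large, so $\tmix\le JT\le C|G|^C$.\qed

\subsection{Proof of Corollary~\ref{cor:main}: Cluster dynamics and relaxation in a phase}\

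\step1 Proof of (i).

The spectral gap of a reversible continuous-time chain is at least $(C\tmix)^{-1}$. By Theorem~\ref{th:main}, the discrete-time heat-bath chain, which updates one uniformly chosen edge per step, therefore has gap at least $(C|G|^C)^{-1}$.

We use Ullrich's comparison theorem~\cite{Ull2,Ull}: on any finite graph, the gap of the Swendsen--Wang chain is at least the gap of this single-edge chain, up to a positive factor depending only on $p$ and $q$. We apply it to $G$, or to the box with its boundary vertices identified. The Swendsen--Wang chains on colorings and on edges are the two products of a pair of adjoint kernels, so they are positive semidefinite and have the same nonzero eigenvalues. Every coloring has probability at least $e^{-C|G|}$. The mixing time is thus at most $C|G|$ times the inverse gap, which proves~(i).

\step2 Proof of (ii).

Let $\omega_t$ be the free dynamics on $G$ started from $\varnothing$. Let $x$ be an endpoint of $e\in G$, and set $G':=G\cap B_{2r}(x)$ for an integer $r\ge1$. The process $\omega_t$ dominates the free dynamics on $G'$ started from $\varnothing$, whose mixing time is at most $Cr^C$. With Lemma~\ref{lem:local} this gives
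\[0\le\phi_G(e\in\omega)-\mathbb P(e\in\omega_t)\le Ce^{-r/C}+2^{-\lfloor t/(Cr^C)\rfloor}.\]
For $t\ge1$ take $r=\lceil t^{1/(C+1)}\rceil$. After enlarging $C$, the right-hand side is at most $C\exp(-t^{1/C})$, and this bound is trivial for $t<1$. The law of $\omega_t$ is stochastically dominated by $\phi_G$, so summing over $e$ bounds the total variation distance.\qed

\end{document}
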